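# Generic singularities of 2-dimensional minimal sets in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the singularities of 2-dimensional soap films in $\mathbb R^4$, and in closed 4-manifolds, for a generic metric in any conformal class. Only triple curves, tetrahedral points and transversal double points occur. The main step is to list the stationary nets of $\mathbb S^3$ with Morse index at most 4. We do this with a Dirac operator that lives on the net.

**AMS classification.** 28A75, 49Q05, 49Q20, 58J30

**Key words.** Minimal sets, Classification of singularities, Generic regularity, Geodesic nets, Spectral flow.

## 0 Introduction and preliminaries

The aim of this article is to find the generic form of Plateau's laws in ambient dimension 4.

Throughout, $(M,g)$ is $\mathbb R^4$ or a closed Riemannian 4-manifold, and $U\subset M$ is open. A *weight* is a smooth function $f$ on $M$, bounded together with each of its derivatives, with $\inf f>0$. The weights form a Baire space $\mathcal W$ for the uniform convergence of all derivatives. We set $\mathcal A_f(E)=\int_Ef\,dH^2$. This is the area of $E$ in the metric $fg$.

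**Definition 0.1** (Almgren minimal sets [Alm]). A *deformation* in $U$ is a Lipschitz map $\varphi:U\to U$, joined to the identity by a continuous homotopy for which the points that move, and their images, stay in a compact subset of $U$. A relatively closed set $E$ of locally finite measure is *minimal* for a metric $h$ if $H^2_h(E\setminus\varphi(E))\le H_h^2(\varphi(E)\setminus E)$ for all deformations $\varphi$. We always take $E$ *reduced*, that is, equal to the support of $H^2\llcorner E$.

**Definition 0.2** (Solutions). A *Plateau class* is a nonempty class $\mathcal F$ of relatively closed rectifiable subsets of $U$ of finite $H^2$ measure, stable under deformations in $U$. A *solution* for the weight $f$ is a reduced set $E$ such that $H^2\llcorner F_k\rightharpoonup H^2\llcorner E$ in $U$, for some minimizing sequence $(F_k)$ of $\mathcal A_f$ in $\mathcal F$.

For example, $U$ may be the complement of a boundary curve, and $\mathcal F$ the class of rectifiable sets that span it in Reifenberg's sense, with any coefficient group. The deformations of a given rectifiable set of finite measure form another example. Solutions always exist and are minimal sets. If the infimum is attained, the reduced part of any minimizer is a solution.

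Taylor [Ta] proved that a 2-dimensional minimal set in $\mathbb R^3$ is locally $C^{1,\alpha}$ equivalent to a plane, a $\mathbb Y$ set (three half planes at $120^\circ$), or a $\mathbb T$ set (the cone over the edges of a regular tetrahedron). David [D1, D2] showed that in any codimension the local models are still the minimal cones. It remains to list these cones.

In $\mathbb R^4$, two more kinds are known, both due to Liang: unions of two almost orthogonal planes [L1], and the product $Y\times Y$ of two planar triple junctions [L2]. Recent work gives new cones in higher dimensions [HLZ] and treats boundary cones in $\mathbb R^3$ [DG], but the list in $\mathbb R^4$ has remained open. The proof in $\mathbb R^3$ starts from the enumeration of the ten stationary nets of $\mathbb S^2$, and nothing similar is available for $\mathbb S^3$.

For minimizing hypersurfaces, where the cones are not classified either, one asks which singularities survive a small change of the data. See Hardt and Simon [HS], Smale [Sm], Li and Wang [LW], and Chodosh, Mantoulidis and Schulze [CMS]. In higher codimension, see White [Wh] for surfaces modulo 2, and Liu [Liu] for obstructions. Our main theorem answers this question for soap films in dimension 4 (see Section 6).

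**Theorem 6.1.** *Let $\mathcal F$ be a Plateau class. For every $f$ in a residual subset of $\mathcal W$ there is exactly one solution $E$. Near each of its points, $E$ is one of the following:*

*$1^\circ$ a smooth surface;*

*$2^\circ$ three smooth surfaces that meet at $120^\circ$ along a smooth curve;*

*$3^\circ$ a $C^{1,\alpha}$ image of a $\mathbb T$ set, whose tangent cone is a $\mathbb T$ set;*

*$4^\circ$ two smooth surfaces that cross transversally at one point.*

It rests on a classification of cones in flat space, in which no genericity is involved.

**Definition 0.3** (Nets). A *net* $X\subset\mathbb S^3$ is a nonempty finite union of great circles and arcs of great circles, called edges. Edges meet only at their ends, and at each end (a vertex) exactly three of them meet, at $120^\circ$.

**Theorem 3.1.** *A net has Morse index at most 4 if and only if the cone over it is a plane, a $\mathbb Y$ set, a $\mathbb T$ set, a union of two transversal planes, or a copy of $Y\times Y$.*

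Thus a spectral condition singles out exactly the five known kinds of cones. One may compare with Urbano's theorem on minimal surfaces of low index in $\mathbb S^3$ [Ur]. We do not prove that there is no other minimal cone in $\mathbb R^4$. We prove that any other one, and $Y\times Y$ itself, disappears under a generic change of the weight. We also do not determine which pairs of planes are minimal.

Here is the idea of Theorem 3.1. In $\mathbb S^3$ the normal space of an edge is a plane, and the junction conditions at a vertex are Lagrangian. As a result the Jacobi operator of a net is $D^2-1$, for a self-adjoint first order operator $D$. We conjugate $D$ by the position vector, seen as a unit quaternion. The spectral flow between the two operators is zero, because a graph is contractible in $\mathbb S^3$. However, one explicit eigenvalue rises with the largest possible speed. If the index is at most 4, an eigenvalue must then fall with the largest possible speed, and this imposes a linear relation on the planes of all the edges. The use of gauge transformations to locate Dirac eigenvalues is due to Vafa and Witten [VW].

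The passage to Theorem 6.1 combines known ideas: Simon's use of the Łojasiewicz inequality [S1], a conformal penalization as in [Sm], and the principle, central in [LW], that a persistent singularity restricts the growth of Jacobi fields. The cone $Y\times Y$ passes this linear test. We remove it by means of a cubic term, in the spirit of Adams and Simon [AS].

The article is organized as follows.

In Section 1 we recall known results and define the residual set of weights.

In Section 2 we introduce $D$, and in Section 3 we prove Theorem 3.1.

In Section 4 we estimate the difference of two nearby minimal sets.

In Section 5 we perturb the weight near a singular point.

In Section 6 we prove Theorem 6.1, except for a lemma on $Y\times Y$, which is proved in Section 7.

**Some useful notation**

$B_r$ is the open ball of radius $r$ centered at $0$, and $A(r,s)=\{r\le|x|\le s\}$;

$h_0$ is the Euclidean metric;

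$\theta_E(x)$ is the density of $E$ at $x$, equal to 1 for a plane;

$a^\perp$ is the component of a vector $a$ normal to the surface under consideration;

$d_A(E,F)$ is the larger of $\sup_{E\cap A}\operatorname{dist}(\cdot,F)$ and $\sup_{F\cap A}\operatorname{dist}(\cdot,E)$.

## 1 Solutions for a generic weight

Every metric below is of the form $fg$, possibly read in a chart and dilated. After a fixed isometric embedding $M\subset\mathbb R^N$, our minimal sets are almost minimal in $\mathbb R^N$ with gauge $Cr$, and have bounded mean curvature. So the following results apply.

**(1.1)** Every minimizing sequence has a subsequence that converges to a solution, and solutions are minimal for $fg$ (Labourie [La]; see also [DDG]). For closed $M$, apply this in a tubular neighborhood with the weight $(f\circ\pi)(1+C\operatorname{dist}(\cdot,M))$, for which the projection $\pi$ onto $M$ does not increase area.

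**(1.2)** Minimal sets are stationary and satisfy the monotonicity formula. Given minimal sets for a converging sequence of metrics, a subsequence converges to a minimal set, locally in Hausdorff distance and as measures. Density is upper semicontinuous under this convergence. A Euclidean minimal set with constant density ratios at a point is a cone. In particular, tangent cones are minimal cones of $\mathbb R^4$ ([All], [D1], [La]).

**(1.3)** A minimal cone is the cone over a net ([D1], Proposition 14.1). Unless it is a plane or a $\mathbb Y$ set, its density exceeds $3/2$ and no nonzero vector is tangent to all its faces.

**(1.4)** Suppose the metric is close to $h_0$, and a minimal set is close in $B_1$ to a plane or a $\mathbb Y$ set centered at $0$. Then in $B_{1/2}$ it consists of one sheet, or of three sheets with a common boundary. The sheets are graphs of small $C^{1,\alpha}$ norm over the planes of the model ([All], [S2], [D2], [CES]).

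We fix $\mathcal F$ and set $m(f)=\inf_{\mathcal F}\mathcal A_f$.

**Lemma 1.5.** *$1^\circ$ If $f_j\to f$ and $E_j$ is a solution for $f_j$, then a subsequence of $(E_j)$ converges to a solution for $f$.*

*$2^\circ$ Let $E,E'$ be solutions for $f,f'$, where $f-f'$ has compact support in $U$. If $\Phi,\Psi$ are diffeomorphisms generated by vector fields with compact support in $U$, then*
$$\mathcal A_f(E)+\mathcal A_{f'}(E')\le\mathcal A_f(\Phi(E'))+\mathcal A_{f'}(\Psi(E)).\tag{1.6}$$

Proof. For $1^\circ$, choose $F_j\in\mathcal F$ almost minimizing for $f_j$ and weakly close to $E_j$. This sequence is minimizing for $f$, and (1.1) applies.

For $2^\circ$, let $F_k\to E$ be minimizing. Any varifold limit of $(F_k)$ is stationary for $fg$ and has the same mass measure as $E$. By Allard's rectifiability theorem it is the varifold of $E$. Passing to the limit in $m(f')\le\mathcal A_{f'}(\Psi(F_k))$, we get
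$$m(f')-m(f)\le\mathcal A_{f'}(\Psi(E))-\mathcal A_f(E).$$
Add the symmetric inequality. $\square$

**Lemma 1.7.** *The densities of the minimal cones of $\mathbb R^4$ form a finite set.*

Proof. Let $X$ be the net of a minimal cone. Mark its vertices, and enough other points to cut it into arcs shorter than $\pi/2$. For a nearby position $v$ of the marked points, let $L(v)$ be the length of the corresponding union of geodesic arcs. This function is real analytic and critical at $X$. By the Łojasiewicz inequality there is $\kappa\in(0,1)$ such that, near $X$,
$$|L(v)-L(X)|\le C|\nabla L(v)|^{1+\kappa}.\tag{1.8}$$
By (1.4), the net of a nearby minimal cone is a critical point of $L$, so it has the same length. We conclude by the compactness of the set of minimal cones. $\square$

Fix a countable basis of open balls $B\Subset U$. Let $\Theta_B(f)$ be the largest density at a point of $\overline B$ of a solution for $f$, or $0$ if no solution meets $\overline B$.

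**Proposition 1.9.** *There is a residual set $\mathcal G\subset\mathcal W$ such that every $f\in\mathcal G$ has exactly one solution, and each $\Theta_B$ is constant near $f$.*

Proof. The function $\Theta_B$ is upper semicontinuous and takes finitely many values. Hence it is locally constant on a dense open set.

Let $\psi\in C_c^\infty(U)$ and $k\ge1$. Consider the weights that have two solutions with $|\int_E\psi-\int_{E'}\psi|\ge1/k$. They form a closed set by Lemma 1.5. The function $t\mapsto m(f+t\psi)$ is concave, and for each solution $E$ for $f+t\psi$, the number $\int_E\psi$ is a supergradient at $t$. Since a concave function is differentiable off a countable set, our closed set has empty interior. Let $k$ vary, and let $\psi$ run over a countable dense family. $\square$

## 2 The Dirac operator of a net

Identify $\mathbb R^4$ with the quaternions $\mathbb H$. Let $X$ be a net and $\mathbf C$ the cone over it. Parametrize an edge $e$ by arc length $x(\sigma)$, with tangent $\tau=x'$. The unit imaginary quaternions
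$$p_e=\bar x\tau,\qquad q_e=\tau\bar x$$
and the normal plane $N_e=\{x,\tau\}^\perp$ are constant along $e$. An element of $N_e$ has the form $s=xa$, with $a$ imaginary and orthogonal to $p_e$. The vector product in $T_x\mathbb S^3=x\operatorname{Im}\mathbb H$ gives a rotation of $N_e$ by a right angle:
$$Js=\tau\times s=xp_ea=q_es=-sp_e.\tag{2.1}$$

At a vertex $v$, orient the three edges away from $v$. Let $\Lambda_v\subset\bigoplus_{e\ni v}N_e$ be the space of triples formed by the three projections of one vector of $T_v\mathbb S^3$. A normal field on $X$ is *admissible* if it is $W^{1,2}$ on each edge and its values at each vertex $v$ lie in $\Lambda_v$. For such a field set
$$Ds=Js'.$$
This does not depend on the orientations of the edges.

**Lemma 2.2.** *The operator $D$ is self-adjoint in $L^2$ with compact resolvent. Its spectrum is unbounded in both directions.*

Proof. Up to sign, the boundary term at $v$ in $\langle Ds,\tilde s\rangle-\langle s,D\tilde s\rangle$ is the symplectic form $\sum_{e\ni v}Js_e\cdot\tilde s_e$ on a space of dimension 6. If $s,\tilde s$ come from the vectors $a,b$, it equals $\det(\sum_e\tau_e,a,b)=0$. Since $\dim\Lambda_v=3$, the space $\Lambda_v$ is Lagrangian, and so $D^*=D$. The resolvent is compact by Rellich's theorem. For the last assertion, test $D$ on fields supported in one edge that rotate rapidly in either direction. $\square$

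The second variation of the length of $X$ is $\|Ds\|^2-\|s\|^2$. So the *Morse index* of $X$ is the number of eigenvalues of $D$ in $(-1,1)$.

The second variation of the area of $\mathbf C$ is the Dirichlet integral of the normal field. So, for a basis of eigenfunctions $Ds_k=\mu_ks_k$, the Jacobi fields on an annulus of $\mathbf C$ have the form
$$\sum_k\big(a_k|x|^{|\mu_k|}+b_k|x|^{-|\mu_k|}\big)s_k(x/|x|),\tag{2.3}$$
where the coefficient is $a_k+b_k\log|x|$ if $\mu_k=0$. The kernel of $D$ contains the *translations* $a^\perp$, $a\in\mathbb R^4$. They form a space of dimension 2 for a plane, 3 for a $\mathbb Y$ set, and 4 otherwise.

**Definition 2.4.** We say that $X$ *has no slow Jacobi field* if $0$ is the only eigenvalue of $D$ in $(-1,1)$, and $\ker D$ consists of translations.

**Lemma 2.5.** *The nets of the five kinds of cones in Theorem 3.1 have no slow Jacobi field. For $Y\times Y$, the eigenvalues of $D$ are integers and $\dim\ker(D^2-1)=10$.*

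Proof. On a great circle the spectrum is $\mathbb Z$ and the kernel has dimension 2. This settles one or two planes.

Let $X$ be a connected net with $V>0$ vertices in a great 2-sphere. Let $\alpha$ be the component of $s$ normal to this sphere, and $\beta$ the other component. Admissibility means that $\alpha$ is continuous, and that the outgoing values of $\beta$ sum to zero at each vertex. In the kernel, $\alpha$ is constant and $\beta$ is a circulation on the graph. Hence
$$\dim\ker D=2+V/2.\tag{2.6}$$
Suppose now that all edges have length $\ell\le\pi$, and $Ds=\mu s\neq0$ with $|\mu|<1$. Then $\alpha\ne0$, $\alpha''=-\mu^2\alpha$, and the outgoing derivatives of $\alpha$ sum to zero at each vertex. It follows that $3\cos\mu\ell$ is an eigenvalue of the adjacency matrix. This is impossible for $\mathbb Y$, where $\ell=\pi$ and the eigenvalues are $\pm3$. It is also impossible for $\mathbb T$, where $\cos\ell=-1/3$ and the eigenvalues are $3$ and $-1$.

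For $Y\times Y\subset\mathbb C\times\mathbb C$, let $x_k$ and $y_l$ be the cube roots of unity in the two factors. The edge from $x_k$ to $y_l$ has length $\pi/2$, and there $s=\alpha_{kl}\,ix_k+\beta_{kl}\,iy_l$. The conditions on $\alpha$ are that $\alpha_{kl}(0)$ is independent of $l$, and that $\sum_k\alpha_{kl}(\pi/2)=0$. In each index, split $\mathbb R^3$ into the constants and their orthogonal complement. This gives nine scalar problems on $[0,\pi/2]$: two Neumann, two Dirichlet and five mixed. The same holds for $\beta$. So the frequencies are integers, $0$ has multiplicity 4, and $1$ has multiplicity 10. $\square$

In particular, a net has index at most 4 exactly when it has no slow Jacobi field.

## 3 Nets without slow Jacobi fields

**Theorem 3.1.** *A net has Morse index at most 4 if and only if the cone over it is a plane, a $\mathbb Y$ set, a $\mathbb T$ set, a union of two transversal planes, or a copy of $Y\times Y$.*

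The following lemma is the key point.

**Lemma 3.2.** *Suppose that $X$ has no slow Jacobi field. Then either all the $q_e$ lie in one plane through the origin of $\operatorname{Im}\mathbb H$, or there is a linear map that sends $q_e$ to $p_e$ for every edge $e$.*

Proof. Consider $D_0=D\otimes1$, acting on normal fields tensored over $\mathbb R$ with $\mathbb H$. Quaternions act on the second factor by left multiplication. Let $y:X\to\mathbb S^3$ be continuous, and smooth on each closed edge. Multiplication by $y$ is an isometry $U_y$ that preserves the domain of $D_0$, and
$$U_y^{-1}D_0U_y=D_0+J\otimes\bar yy'.\tag{3.3}$$
For the inclusion $y=x$, the last term is $\Gamma=J\otimes p_e$. It is symmetric, and $\Gamma^2=1$. Set $D_t=D_0+t\Gamma$.

*Step 1: labelling the eigenvalues.* For a bounded symmetric operator $V$, the eigenvalues of $D_0+V$, repeated with multiplicity, can be labelled by $\mathbb Z$ in nondecreasing order. The labelling is unique up to a shift. Near a given $V$ we obtain a continuous labelling by counting from a point of the resolvent set. The space of all $V$ is convex, so there is a global continuous labelling $\mu_k(V)$.

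Along a line $V+tW$, the eigenvalues form analytic branches with derivative $\langle W\phi,\phi\rangle$, where $\phi$ is a unit eigenvector ([Ka], VII.3). Hence $|\mu_k(V+W)-\mu_k(V)|\le\|W\|$.

Since $X$ omits a point of $\mathbb S^3$, the constant map $1$ can be joined to the inclusion by a smooth path of maps $y$ as above. By (3.3), $\mu_k(J\otimes\bar yy')$ stays in the discrete spectrum of $D_0$ along this path, so it is constant. Therefore the functions $\mu_k(t)=\mu_k(t\Gamma)$ satisfy
$$\mu_k(1)=\mu_k(0),\qquad|\mu_k(t)-\mu_k(t')|\le|t-t'|.\tag{3.4}$$

*Step 2: an eigenvalue that rises.* Identify $N_e\otimes\mathbb H$ with the real linear maps $\phi:N_e\to\mathbb H$. Then $(\Gamma\phi)(s)=-p_e\phi(Js)$. By hypothesis, $\ker D_0$ consists of the restrictions of the real linear maps $\mathbb H\to\mathbb H$. For $\phi(s)=\bar s$, formula (2.1) gives
$$(\Gamma\phi)(s)=-p_e\,\overline{(-sp_e)}=-p_e^2\,\bar s=\phi(s).$$
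So $t$ is an eigenvalue of $D_t$ for every $t$.

*Step 3: an eigenvalue that falls.* If $\mu_k(0)\ne0$, then $|\mu_k(t)|\ge1-t$ by hypothesis and (3.4). So for $0<t<1/2$, the eigenvalue $t$ has a label $k$ with $\mu_k(0)=0$. Take the largest label $k$ with $\mu_k(0)=0$. Then $\mu_k(1/2)\ge1/2$, and (3.4) forces $\mu_k(t)=1-t$ on $[1/2,1]$.

Let $\psi_t$ be corresponding unit eigenvectors. They satisfy $D_1\psi_t=(1-t)(1+\Gamma)\psi_t$. As $t\uparrow1$, a subsequence converges to a unit vector $\psi\in\ker D_1$. We have $\langle(1+\Gamma)\psi_t,\psi\rangle=0$ and $1+\Gamma\ge0$, so $\Gamma\psi=-\psi$.

*Step 4: the linear relation.* The element $U_x\psi$ of $\ker D_0$ is the restriction of a nonzero real linear map $A:\mathbb H\to\mathbb H$. Since $U_x\Gamma U_x^{-1}=J\otimes q_e$, the equation $\Gamma\psi=-\psi$ becomes
$$A(q_es)+q_eA(s)=0\quad\text{for all }e\text{ and all }s\in N_e.$$
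Every real linear map of $\mathbb H$ can be written $A(s)=sc_0+isc_1+jsc_2+ksc_3$ with $c_0,\dots,c_3\in\mathbb H$. For $q=q^1i+q^2j+q^3k$, put $c(q)=\sum_aq^ac_a$. Then by (2.1),
$$0=A(q_es)+q_eA(s)=2q_esc_0-2s\,c(q_e)=-2s\big(p_ec_0+c(q_e)\big).$$
If $c_0\ne0$, then $p_e=-c(q_e)c_0^{-1}$. If $c_0=0$, all the $q_e$ lie in the kernel of the nonzero linear map $c$. $\square$

**Proof of Theorem 3.1.** One implication is Lemma 2.5. Suppose that $X$ has no slow Jacobi field. Each component of $X$ contributes at least 2 to $\dim\ker D\le4$, and at least 3 if it has a vertex. So a disconnected net consists of two great circles. We may now assume that $X$ is connected and has vertices.

Apply Lemma 3.2 also to the conjugate net $\bar X$, which exchanges $p_e$ and $-q_e$. The map $x\wedge\tau\mapsto(\operatorname{Im}\bar x\tau,\operatorname{Im}\tau\bar x)$ is a linear isomorphism from $\wedge_2\mathbb R^4$ onto $(\operatorname{Im}\mathbb H)^2$. So there are two cases.

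*Case 1. The 2-vectors $\xi_e=x\wedge\tau$ span a space $W$ of dimension at most 3.*

The edges at a vertex $v$ span a 3-space $S_v\subset\mathbb R^4$, and their 2-vectors span a plane $W_v\subset W$ of simple 2-vectors. We claim that all the $S_v$ coincide. If not, some edge $e$ joins vertices $v,v'$ with $S_v\ne S_{v'}$. Take unit vectors $\nu\in S_v\cap N_e$ and $\nu'\in S_{v'}\cap N_e$. They are independent, and $W$ is spanned by $\xi_e$, $v\wedge\nu$ and $v'\wedge\nu'$.

If $v'=-v$, then every edge lies on a great circle through $v$. The only vertices are $\pm v$, so $\mathbf C$ is a $\mathbb Y$ set. This contradicts $S_v\ne S_{v'}$.

Otherwise $v,v',\nu,\nu'$ are independent, and the simple elements of $W$ are exactly those of $W_v\cup W_{v'}$. So every vertex is one of $\pm v,\pm v'$. The two other edges at $v$ must then end at $-v$. The third edge at $-v$ lies on the half circle from $v$ to $-v$ that contains $e$, and this half circle does not contain $-v'$. That edge therefore ends at $v'$, where it makes an angle of $180^\circ$ with $e$. This contradiction proves the claim.

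Thus $X$ lies in a great 2-sphere, and it has at most 4 vertices by (2.6). By the classical list of nets in $\mathbb S^2$ ([He], [Ta]), $\mathbf C$ is a $\mathbb Y$ or a $\mathbb T$ set.

*Case 2. The $p_e$ lie in a plane, and the $q_e$ lie in a plane.*

After a rotation $x\mapsto axb$, all the $p_e$ and $q_e$ are orthogonal to $i$. This means that $\tau\perp xi$ and $\tau\perp ix$. Write $x=x_1+x_2\in\mathbb C\oplus\mathbb Cj$. Then $\tau$ is orthogonal to $x$, $ix_1$ and $ix_2$. If $x_1,x_2\ne0$, this determines $\pm\tau$. So all vertices lie on the unit circles of $\mathbb C$ and $\mathbb Cj$, and $X$ is a union of quarter circles joining one circle to the other.

Call the two ends of such a quarter circle neighbors. A vertex has three neighbors, at $120^\circ$ from each other. Any other end has two antipodal neighbors.

Let $v$ be a vertex. Suppose that two of its neighbors are vertices. They have the same three neighbors $v,v',v''$. Then $v'$ and $v''$ each have two neighbors at $120^\circ$, so they have the same three neighbors as $v$. Thus $\mathbf C$ contains a copy of $Y\times Y$.

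Otherwise two neighbors of $v$ are not vertices, and so are neighbors of $-v$. Then $-v$ has the same three neighbors as $v$, and $\mathbf C$ contains a $\mathbb Y$ set. In both situations we conclude by connectedness. $\square$

## 4 Comparison of two minimal sets

We call a minimal set *regular* in an open set if its tangent cones there are planes or $\mathbb Y$ sets.

### 4.1 Linear estimates

Near a point of type $\mathbb Y$, choose coordinates in $\mathbb R\times\mathbb R^3$ so that the model is $\mathbb R\times\bigcup_i\mathbb R_+n_i$. Let $\Lambda\subset\bigoplus_in_i^\perp$ be the image of $\mathbb R^3$ under the three projections, and let $\iota:\bigoplus_in_i^\perp\to\mathbb R^3$ be a linear left inverse. To a map $u=(u_1,u_2,u_3)$ on $S_1=\{|s|<1,\ 0\le t<1\}$, with $u(s,0)\in\Lambda$, we associate the three sheets
$$\Psi_i(s,t)=\big(s,\ (t+n_i\cdot\iota(u))\,n_i+u_i\big).$$
They have a common boundary at $t=0$. By the contraction principle, the sets described in (1.4) can be written in this way, with $u$ small in $C^{1,\alpha}$.

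Their area is the integral of a smooth function of $(s,t,u,Du)$ whose Hessian in $Du$ is close to the identity. So $u$ solves a strongly elliptic system in divergence form, with a Dirichlet condition on the $\Lambda^\perp$ components and the natural condition on the $\Lambda$ components. Schauder theory shows that the sheets are smooth up to the triple curve, and that convergence of regular sets is smooth convergence of $u$ (compare [KNS]). Near a point of plane type we use ordinary graphs.

A normal field on a regular set is *admissible* if it is locally $W^{1,2}$ on each closed sheet, and its three traces on a triple curve are the projections of one vector. The fields $Z^\perp$, with $Z$ a smooth ambient vector field, are dense among admissible fields. The second variation of area along the flow of $Z$ is $Q(Z^\perp)$. Here $Q(\phi)$ equals $\int|\nabla^\perp\phi|^2$ plus terms of order zero, integrated on the sheets and on the triple curves. So for a Lipschitz cutoff $\zeta$, using the trace inequality,
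$$\tfrac12\int|\nabla^\perp(\zeta\phi)|^2-C\int\zeta^2|\phi|^2\le Q(\zeta\phi)=Q(\phi,\zeta^2\phi)+\int|\nabla\zeta|^2|\phi|^2.\tag{4.1}$$
An admissible field $\phi$ is a *Jacobi field* if $Q(\phi,\psi)=0$ for all admissible $\psi$ with compact support.

Let $t$ denote the distance to the triple curves, truncated at 1. For a Lipschitz cutoff $0\le\zeta\le1$ and $\epsilon>0$, we have
$$\int\zeta^4|\phi|^2\le\epsilon\int\zeta^6|\nabla^\perp\phi|^2+C_\epsilon\int_{\operatorname{spt}\zeta}t^4|\phi|^2.\tag{4.2}$$
Indeed, take $c$ small. The region $\{t\ge c\zeta\}$ is controlled by the last term. The rest is covered by segments orthogonal to a triple curve, of length $l=2c\zeta_0$, where $\zeta_0$ is the value of $\zeta$ at the foot. On such a segment $\zeta$ is comparable to $\zeta_0$, and
$$\int_0^l|\phi|^2\le Cl^2\int_0^l|\phi'|^2+Cl^{-4}\int_0^lt^4|\phi|^2.$$
Multiply by $\zeta_0^4$ and integrate along the curve.

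Now let $u,\tilde u$ represent two sets that are minimal for metrics $h,\tilde h$ close to $h_0$. The difference $w=\tilde u-u$ solves a linear system of the same type, with Hölder coefficients and with data controlled by $\|h-\tilde h\|_{C^2}$. The Caccioppoli inequality with the cutoff $\zeta^3$, then (4.2), then the Schauder estimate, give
$$\|w\|_{C^{1,\alpha}(\frac12S_1)}\le C\big(\|t^2w\|_{L^2(S_1)}+\|h-\tilde h\|_{C^2}\big).\tag{4.3}$$
The same holds near a point of plane type, without the factor $t^2$.

We say that $\tilde E_j$ *differs from $E_j$ by $\lambda_j\phi$* if $w_j/\lambda_j$ converges in $C^1$ in every chart, and $\phi$ is the normal part of the limiting variation of the sheets.

**Lemma 4.4.** *Let $E_j,\tilde E_j$ be minimal for metrics $h_j,\tilde h_j\to h$. Suppose that both converge to a set $E$ that is regular in an open set $\Omega$. Suppose also that $\lambda_j\to0$, and that $d_K(E_j,\tilde E_j)+\|h_j-\tilde h_j\|_{C^2(K)}=O(\lambda_j)$ for each compact $K\subset\Omega$.*

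*Then, along a subsequence, $\tilde E_j$ differs from $E_j$ by $\lambda_j\phi$ for an admissible field $\phi$ on $E\cap\Omega$. If the metrics differ by $o(\lambda_j)$, then $\phi$ is a Jacobi field. If $h_j=h$ and $\tilde h_j=(1+\lambda_j\eta)h$, then $Q(\phi,\psi)=-\int_E\nabla\eta\cdot\psi$ for all compactly supported admissible $\psi$.*

Proof. In each chart, $\sup|w_j|$ is controlled by the distance between the two sets in a slightly larger chart. Use (4.3), and pass to the limit in the linear system divided by $\lambda_j$. $\square$

### 4.2 Estimates at a singular point

Fix a minimal cone $\mathbf C$ with net $X$.

**Definition 4.5.** A pair $(E,h)$, with $E$ minimal for $h$ in $B_1$, is *$\epsilon$-conical* if $\|h-h_0\|_{C^6(B_1)}\le\epsilon$ and $d_{B_\rho}(E,\mathbf C)\le\epsilon\rho$ for all $\rho\le1$.

The next lemma is Simon's argument [S1], with (1.8) in place of the infinite-dimensional inequality.

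**Lemma 4.6.** *For each $\epsilon>0$ there is $\epsilon'>0$ with the following property. If $E$ is minimal for $h$, $\|h-h_0\|_{C^6(B_1)}+d_{B_1}(E,\mathbf C)\le\epsilon'$, and $\theta_E(0)=\theta_{\mathbf C}(0)$, then $(E,h)$ is $\epsilon$-conical.*

Proof. We may use normal coordinates for $h$. Let $r_k=2^{-k}$, and set
$$W_k=e^{C\epsilon'r_k}\frac{H^2_h(E\cap B_{r_k})}{\pi r_k^2}-\theta_E(0)+\epsilon'r_k,\qquad a_k=(W_{k-2}-W_{k+2})^{1/2}.$$
By monotonicity $W_k$ decreases to $0$, and $a_k^2\ge\epsilon'r_k$. Moreover $W_1$ is small with $\epsilon'$, so by (1.2) the set $E$ is close to some minimal cone at every scale.

Suppose that $k\ge3$ and that $E/r_k$ is still close to $\mathbf C$. By monotonicity, the field $x^\perp$ on $E/r_k$ has $L^2$ norm at most $Ca_k$ in $A(1/4,4)$. Apply (4.3) to this set and its dilates. We get $\|x^\perp\|_{C^1(A(1/2,2))}\le Ca_k$.

Up to an error $O(\epsilon'r_k)$ and a sign, the derivative of $x^\perp$ is the second fundamental form evaluated on the tangential part of $x$. The sheets are minimal and 2-dimensional, so their whole second fundamental form is $O(a_k)$. Hence the curves of $(E/r_k)\cap\partial B_1$ have geodesic curvature $O(a_k)$, and meet at angles $120^\circ+O(a_k)$ with almost coplanar tangents. The inscribed geodesic configuration $v$ satisfies $|\nabla L(v)|\le Ca_k$, and the slice has length at most $L(v)+Ca_k^2$.

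By stationarity, the area of $E/r_k$ in $B_1$ is at most half this length, up to $O(\epsilon'r_k)$. So (1.8) gives $W_k\le Ca_k^{1+\kappa}$, and then $W_{k-2}\le Ca_k^{1+\kappa}$. With $\beta=\kappa/(1+\kappa)$, we obtain
$$a_k\le C(W_{k-2}-W_{k+2})W_{k-2}^{\beta-1}\le C(W_{k-2}^\beta-W_{k+2}^\beta).$$
Between the radii $r_k$ and $r_{k+1}$, the rescaled slice moves by at most $Ca_k$. These displacements add up to at most $CW_1^\beta$. So, by induction, all the slices stay as close to $X$ as we wish. $\square$

In particular, if $\mathbf C$ is one tangent cone of a minimal set, then all small dilates at that point are $\epsilon$-conical, and the set is regular in a punctured neighborhood.

**Lemma 4.7.** *Let $\gamma\in(0,1)$, and suppose that $\pm\gamma$ are not eigenvalues of $D$. There are $\epsilon,C>0$ such that for any two $\epsilon$-conical pairs, $d(\rho)=d_{A(\rho/2,\rho)}(E,\tilde E)$ satisfies*
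$$d(\rho)\le C\rho^\gamma\big(d(1/2)+\|h-\tilde h\|_{C^2(B_1)}\big)\quad\text{for }\rho\le1/2.$$

Proof. The number $N=\sup_{\rho\le1/2}\rho^{-\gamma}d(\rho)$ is finite, because $d(\rho)\le C\epsilon\rho$. If the lemma fails, there are pairs with $\epsilon_j\to0$ and $d_j(1/2)+\|h_j-\tilde h_j\|_{C^2}=o(N_j)$. Choose $\rho_j$ with $d_j(\rho_j)\ge N_j\rho_j^\gamma/2$.

If $\rho_j\to0$, dilate by $1/\rho_j$ and apply Lemma 4.4 with $\lambda_j=N_j\rho_j^{\gamma-1}$. We get a nonzero Jacobi field on $\mathbf C\setminus\{0\}$ bounded by $C|x|^\gamma$. This contradicts (2.3).

Otherwise take $\lambda_j=N_j$. We get a nonzero Jacobi field on $\mathbf C\cap B_{1/2}\setminus\{0\}$ that vanishes for $|x|>1/4$. This also contradicts (2.3). $\square$

## 5 Perturbation of the weight near a singular point

Let $f_0\in\mathcal G$, and let $E$ be its solution. Let $x_0\in E$ be a point whose tangent cone $\mathbf C$ is neither a plane nor a $\mathbb Y$ set. Choose a ball $B\ni x_0$ of our basis such that $E$ is regular at all points of $\overline B\setminus\{x_0\}$. By (1.3) and Proposition 1.9, $\Theta_B=\theta_E(x_0)$ in a neighborhood of $f_0$.

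We first make $E$ strictly stable. Near a regular point, extend each sheet smoothly, and form the product of the squared distances to the one or three extended sheets. Cover $E\cap B\setminus\{x_0\}$ by countably many such neighborhoods, and add up these functions, with cutoffs and rapidly decreasing positive coefficients. We obtain a smooth function $b\ge0$, with compact support in $U$, that vanishes on $E$. We take it so small that $\Theta_B=\theta_E(x_0)$ near the weight
$$f=f_0/(1-b).$$
We have $m(f)=m(f_0)$, and minimizing sequences for $f$ are minimizing for $f_0$. So $E$ is the only solution for $f$.

Put $h=fg$, and take a chart with $x_0=0$ and $h(0)=h_0$. For small $r$ set $E_r=E/r$ and $h_r(x)=h(rx)$. Fields on $E_r$ and on $\mathbf C$ are compared through the charts of Section 4.

**Proposition 5.1.** *$1^\circ$ The net of $\mathbf C$ has no slow Jacobi field.*

*$2^\circ$ Let $k\in\ker(D^2-1)$ and $\epsilon>0$. For every small $r$ there are a sequence $\delta\to0$ and $\epsilon$-conical pairs $(\tilde E_\delta,\tilde h_\delta)$ such that:*

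- *$\tilde h_\delta(0)=h_0$ and $\|\tilde h_\delta-h_r\|_{C^2(B_1)}\le\epsilon\delta$;*
- *$\tilde E_\delta$ differs from $E_r$ by $\delta\phi$, where $\|\phi-|x|k\|_{C^1(A(1/10,1/2))}\le\epsilon$.*

Fix $\gamma\in(0,1)$ larger than $|\mu|$ for every eigenvalue $\mu\in(-1,1)$ of $D$. In the next two lemmas $r$ is small and fixed. We work in the dilated coordinates, and write $E,h$ for $E_r,h_r$. All integrals are taken in the metric $h$.

Let $\mathcal D$ be the space of admissible fields with compact support in $E\cap B_5\setminus\{0\}$, and set
$$P(\phi)=\tfrac12\int_{E\cap B_5}\nabla^2b(\phi,\phi).$$
For each compact $K\subset B_5\setminus\{0\}$ we have $P(\phi)\ge c_K\int_Kt^4|\phi|^2$. Since $E$ is minimal for $f_0g$, we also have $Q\ge2P$ on $\mathcal D$. Let us deduce that
$$\|\phi\|^2_{W^{1,2}(K)}\le C_KQ(\phi)\quad\text{for }\phi\in\mathcal D.\tag{5.2}$$
Take a cutoff $\zeta$ equal to 1 on $K$, and put $\zeta_1=\sin(\pi\zeta^3/2)$, $\zeta_2=\cos(\pi\zeta^3/2)$. By the identity in (4.1),
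$$Q(\zeta_1\phi)+Q(\zeta_2\phi)\le Q(\phi)+C\int\zeta^4|\phi|^2.$$
Drop the nonnegative term $Q(\zeta_2\phi)$. Then (4.1) and (4.2) give (5.2).

Let $\mathcal H$ be the completion of $\mathcal D$ for $Q$. By (5.2) its elements are admissible fields, and their scalar product with an element of $\mathcal D$ is still given by the integral formula for $Q$.

By a *force* we mean a smooth normal field $F$ whose support is a compact set of points of plane type in $\{2<|x|<3\}$.

**Lemma 5.3.** *For every force $F$ there are an admissible field $u$ on $E\cap B_5\setminus\{0\}$ and a vector $a$ such that, for all $\phi\in\mathcal D$,*
$$Q(u,\phi)=\langle F,\phi\rangle,\tag{5.4}$$
$$P(u-\phi)\le Q(\phi)-2\langle F,\phi\rangle+\langle F,u\rangle,\tag{5.5}$$
*and*
$$|a|+\sup_{B_{1/2}}|x|^{-\gamma}|u-a^\perp|\le C\|u\|_{L^2(A(\rho_1,1))}.\tag{5.6}$$
*The constants $C$ and $\rho_1\in(0,1/10)$ do not depend on $r$ or $F$.*

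Proof. Choose a smooth function $\eta$, supported near the support of $F$, with $\eta=0$ and $\nabla\eta=-F$ on $E$. Then $\eta^2\le Cb$. For small $\delta>0$, the weight $f_\delta=(1+\delta\eta)f$ satisfies $\Theta_B(f_\delta)=\theta_E(0)$. So it has a solution $E^\delta$ with a point $x_\delta\in\overline B$ of density $\theta_E(0)$. By Lemma 1.5 and upper semicontinuity, $E^\delta\to E$ and $x_\delta\to0$.

*Step 1: existence of $u$.* Apply (1.6) to $f_0$ and $f_\delta$, with $\Phi=\Psi=\mathrm{id}$. It gives $\int_{E^\delta}b\le-\delta\int_{E^\delta}\eta$. By the Cauchy–Schwarz inequality, $\int_{E^\delta}b\le C\delta^2$.

Let $w$ be the difference of $E^\delta$ and $E$ in a chart. Near a point of plane type we get $\|w\|_{L^2}\le C\delta$. Near a point of type $\mathbb Y$, the form of $b$ gives
$$\int|w|^2(t-C_1|w|)_+^4\le C\delta^2.$$
Fix $s$ and let $\lambda=|w(s,0)|$. Since $w\to0$ in $C^1$, we have $t-C_1|w|\ge t/2$ for $t\ge4C_1\lambda$, and $|w|$ is comparable to $\lambda$ for $t\le8C_1\lambda$. So the integral of $t^4|w|^2$ over $[0,4C_1\lambda]$ is controlled by the one over $[4C_1\lambda,8C_1\lambda]$. Hence $\|t^2w\|_{L^2}\le C\delta$.

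By (4.3) and Lemma 4.4, along a sequence $\delta\to0$ the set $E^\delta$ differs from $E$ by $\delta u$, where $u$ satisfies (5.4).

*Step 2: proof of (5.5).* By density we may take $\phi=Z^\perp$, with $Z$ smooth and compactly supported in $B_5\setminus\{0\}$. Let $\Phi_t$ be the flow of $Z$. Since $E^\delta$ is stationary for $f_\delta g$ and converges to $E$,
$$\mathcal A_{f_\delta}(\Phi_{-\delta}E^\delta)-\mathcal A_{f_\delta}(E^\delta)=\tfrac12\delta^2Q(\phi)+o(\delta^2).$$
The set $\Phi_{-\delta}E^\delta$ differs from $E$ by $\delta(u-\phi)$, and $f_0-f_\delta=-(b+\delta\eta)f$. So by Fatou's lemma,
$$\limsup\ \delta^{-2}\big(\mathcal A_{f_0}-\mathcal A_{f_\delta}\big)(\Phi_{-\delta}E^\delta)\le\langle F,u-\phi\rangle-P(u-\phi).$$
Finally,
$$\mathcal A_{f_\delta}(\Phi_\delta E)-\mathcal A_{f_0}(E)=\delta^2\big(\tfrac12Q(\phi)-\langle F,\phi\rangle\big)+o(\delta^2).$$
By (1.6), the sum of these three differences of areas is nonnegative. This is (5.5).

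*Step 3: proof of (5.6).* In $B_1$, the set $E^\delta-x_\delta$ is minimal for $h(\cdot+x_\delta)$, and it has density $\theta_{\mathbf C}(0)$ at the origin. By Lemma 4.6 it is $\epsilon$-conical, if first $r$ and then $\delta$ are small. So Lemma 4.7 applies to it and $E$.

Suppose that $|x_\delta|/\delta\to\infty$ along a subsequence. Dividing by $|x_\delta|$, we find a unit vector $a$ with $|a^\perp|\le C|x|^\gamma$ on $E$. Then $a$ is tangent to all the faces of $\mathbf C$, contrary to (1.3).

So we may assume that $x_\delta/\delta\to a$. Dividing by $\delta$, we obtain
$$|u-a^\perp|\le C|x|^\gamma\Big(\sup_{A(1/5,3/5)}|u|+|a|\Big)\quad\text{in }B_{1/2}.$$
By (1.3), $\max_{|x|=\rho}|a^\perp|\ge c|a|$ for all $\rho\le1/2$. Choose $\rho_1$ with $C(2\rho_1)^\gamma\le c/2$. Evaluating at $|x|=2\rho_1$ gives $|a|\le C\sup_{A(2\rho_1,3/5)}|u|$. Since $u$ is a Jacobi field in $B_2\setminus\{0\}$, interior estimates give (5.6). $\square$

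We call such a field $u$ a *response*. Next we show that responses can be prescribed almost freely outside $B_2$.

**Lemma 5.7.** *Let $\phi_0\in\mathcal D$ be supported in $\{1<|x|<3\}$. There is an admissible field $v$, equal to $\phi_0$ outside $B_2$ and Jacobi in $B_2\setminus\{0\}$, that is a limit of responses in $W^{1,2}(A(1,4))$.*

Proof. Let $\mathcal H_0$ be the closure in $\mathcal H$ of the fields of $\mathcal D$ that vanish outside $B_2$. Let $v$ be the orthogonal projection of $\phi_0$ on $\mathcal H_0^\perp$. It has the first two properties.

The linear form $\ell=Q(v,\cdot)$ vanishes on the fields that vanish on $A(2,3)$. So, by means of a cutoff, it is a continuous form on the Hilbert space of admissible fields in $W^{1,2}(A(1,4))$. A field that is annihilated by all forces vanishes on $A(2,3)$. By the Hahn–Banach theorem, there are forces $F$ with $\|F-\ell\|$ arbitrarily small in the dual of that space.

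Let $u$ be a response to $F$, and let $\chi\in C^\infty_c(B_5)$ be equal to 1 on $B_4$. We claim that $\chi u\in\mathcal H$. Since $E$ has quadratic area growth, there are logarithmic cutoffs $\zeta_k$ that vanish near $0$, equal 1 outside $B_{1/k}$, and satisfy $\int_E|\nabla\zeta_k|^2\to0$. The field $u$ is bounded near $0$ by (5.6). So by (4.1) and (5.4),
$$Q((\zeta_k-\zeta_l)u)=\int|\nabla(\zeta_k-\zeta_l)|^2|u|^2\to0.$$
This proves the claim.

The field $v$ is a limit in $\mathcal H$ of elements of $\mathcal D$ supported in $B_3$. So (5.4) gives $\ell(u)=Q(v,\chi u)=\langle F,v\rangle$, and (5.5) holds with $\phi=v$. Put $w=u-v$. Since $\ell(v)=Q(v)$, we get
$$P(w)\le\ell(v)-\ell(u)+\langle F,u-v\rangle=(F-\ell)(w).$$
Also $Q(w,\cdot)=F-\ell$ on $\mathcal D$. Apply (4.1) with a cutoff $\zeta^3$ equal to 1 on $A(1,4)$, and then (4.2). We obtain
$$\|w\|^2_{W^{1,2}(A(1,4))}\le C\big(P(w)+|(F-\ell)(w)|\big)\le C\|F-\ell\|\,\|w\|_{W^{1,2}(A(1,4))}.$$
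Here $C$ depends on $r$ but not on $F$. The lemma follows. $\square$

**Proof of Proposition 5.1.** Let $s\ne0$ satisfy $D^2s=\mu^2s$ with $0\le\mu\le1$, and suppose that $s$ is orthogonal to the translations. Let $\zeta\in C_c^\infty((1,3))$ with $\zeta(2)=1$. Choose admissible fields $\phi_r$ on $E_r$, supported in $\{1<|x|<3\}$, that converge in $C^1$ to $\zeta(|x|)|x|^\mu s$ as $r\to0$.

Let $v_r$ be given by Lemma 5.7 with $\phi_0=\phi_r$. Choose a response $u_r$, with vector $a_r$, such that $\|u_r-v_r\|_{W^{1,2}(A(1,4))}\le r$. Set $N_r=1+\|u_r\|_{L^2(A(\rho_1,2))}$.

By (5.6), $u_r/N_r$ is uniformly bounded in $B_{1/2}$. By (4.1), applied to $v_r-\phi_r$, it is also bounded in $W^{1,2}(A(3/2,3))$. The constants here are uniform, since $E_r\to\mathbf C$ smoothly away from $0$.

Along a subsequence, $1/N_r\to c$, and $u_r/N_r$ converges to a bounded Jacobi field $u_\infty$ on $\mathbf C\cap B_2\setminus\{0\}$. The convergence holds locally in $C^1$ and in $L^2(A(\rho_1,2))$. The trace of $u_\infty$ on $\partial B_2$ is $c\,2^\mu s$, so $u_\infty=c|x|^\mu s$ by (2.3). Since $c+\|u_\infty\|_{L^2(A(\rho_1,2))}=1$, we have $c>0$. Therefore $u_r\to|x|^\mu s$.

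Passing to the limit in (5.6), we get $\big||x|^\mu s-a^\perp\big|\le C|x|^\gamma$ on $\mathbf C\cap B_{1/2}$, for each limit point $a$ of $a_r$. By orthogonality, $a=0$ and $\mu\ge\gamma$. By the choice of $\gamma$, this means $\mu=1$. This proves $1^\circ$.

For $2^\circ$, we may assume $k\neq0$ and take $s=k$. Let $E^\delta,x_\delta$ be the sets and points that produce $u_r$. Let $(\tilde E_\delta,\tilde h_\delta)$ be the image of $(E^\delta,h_r)$ under
$$x\mapsto h_r(x_\delta)^{1/2}(x-x_\delta).$$
The linear part of this map is $\mathrm{id}+O(r\delta)$, and $\|\tilde h_\delta-h_r\|_{C^2(B_1)}=O(r\delta)$. Along a subsequence, $\tilde E_\delta$ differs from $E_r$ by $\delta(u_r-a_r^\perp+O(r))$. The pairs are $\epsilon$-conical by Lemma 4.6. $\square$

## 6 Plateau's laws in dimension 4

**Theorem 6.1.** *For $f\in\mathcal G$ there is exactly one solution, and near each of its points it has one of the four forms $1^\circ$–$4^\circ$ listed in the introduction.*

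We need one more lemma, whose proof is postponed to the next section.

**Lemma 6.2.** *In the situation of Section 5, $\mathbf C$ is not a copy of $Y\times Y$.*

**Proof of Theorem 6.1.** Uniqueness is part of Proposition 1.9. Let $\mathbf C$ be the tangent cone of the solution $E$ at $x_0$. If it is a plane or a $\mathbb Y$ set, we get $1^\circ$ or $2^\circ$ from (1.4) and Section 4.1.

Otherwise its net has no slow Jacobi field, by Proposition 5.1. By Theorem 3.1 and Lemma 6.2, $\mathbf C$ is a $\mathbb T$ set or a union of two transversal planes. For a $\mathbb T$ set, $3^\circ$ is David's regularity theorem ([D2], Theorem 1.15), since $\mathbb T$ has the full length property.

For two planes, Lemma 4.6 and (1.4) show that $E\setminus\{x_0\}$ consists near $x_0$ of two disjoint minimal annuli, one asymptotic to each plane. By a cutoff argument, the closure of each annulus is stationary. It has density 1 at $x_0$, so it is smooth by Allard's theorem. This gives $4^\circ$. $\square$

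## 7 Proof of Lemma 6.2

In this section $\mathbf C=Y\times Y$. We write $K=\ker(D^2-1)$, and $\Pi$ for the $L^2$ projection on $K$. All pairs satisfy $h(0)=h_0$.

### 7.1 The reduced equation

For a small admissible field $u$ on $X$, let $\Xi(u):X\to\mathbb S^3$ be the radial projection of
$$x+u+\chi\,(\tau_e(v)\cdot\iota(u))\,\tau.$$
Here $\chi$ is a cutoff equal to 1 near the vertices, $v$ is the nearest vertex, and the edge is oriented away from $v$. The vector $\iota(u)$ is computed as in Section 4.1, from the values of $u$ at the three points that lie at the same distance from $v$.

Near $0$, an $\epsilon_0$-conical set is parametrized by $e^{-t}\Xi(u(t))$, $t\ge1$, with $u$ uniformly small in $C^2$. Put $\xi=(u,\dot u)\in C^1(X)\times C^0(X)$. The area is $\int e^{-2t}\mathcal L_h(t,\xi)\,dt$. For the Euclidean metric,
$$\mathcal L_{h_0}(\xi)=\int_X|\partial_\sigma\Xi|\sqrt{1+|(\partial_t\Xi)^\perp|^2}=L(u)+\tfrac12\|\dot u\|_{L^2}^2+O(\|\xi\|\,\|\dot u\|^2),$$
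where $L(u)$ now denotes the length of $\Xi(u)$. The kernel of the Hessian of $L$ at $0$ is $K$.

Let $\mathbf p\in K$ represent the restriction of $\partial_{\dot u}\mathcal L_h$ to $K$. The Euler–Lagrange equation gives $\dot{\mathbf p}-2\mathbf p=\partial_u\mathcal L_h|_K$. So the function $y=\Pi u-\mathbf p/2$ satisfies
$$\dot y=\Pi\dot u-\mathbf p-\tfrac12\partial_u\mathcal L_h|_K=:G_h(t,\xi).\tag{7.1}$$
The map $G_{h_0}$ is smooth and vanishes to second order at $0$. For $k\in K$ we have $G_{h_0}(k,0)=-\frac12\nabla L_3(k)+O(|k|^3)$, where $L_3$ is the cubic term of $L|_K$. Moreover $|G_h-G_{\tilde h}|\le Ce^{-t}\|h-\tilde h\|_{C^2}$, and the same bound holds for the derivative in $\xi$.

Let us compute $L_3$. Because $K$ is the kernel of the Hessian, $L_3(k)$ can be computed along any smooth curve with initial velocity $k$. The space $K$ is the direct sum of the six rotation fields and the four fields generated by the shears
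$$(x,x')\mapsto(x,\ x'+z_1x+z_2\bar x),\qquad z_1,z_2\in\mathbb C.$$
By rotation invariance, $L_3$ depends only on $z=(z_1,z_2)$.

Set $c_{kl}=(z_1x_k+z_2\bar x_k)\cdot y_l$. The sheared edge from $x_k$ to $y_l$ has length $\pi/2-\arcsin(c_{kl}/n_k)$, where $n_k=1+O(|z|^2)$ does not depend on $l$. Since $\sum_lc_{kl}=0$, we find
$$L_3=-\tfrac16\sum_{k,l}c_{kl}^3=-\tfrac38\operatorname{Re}(z_1^3+z_2^3).$$

Split $K$ orthogonally into the rotation fields, with coordinate $\omega\in\mathbb R^6$, and their complement, with coordinate $z$. The planes of $z_1$ and $z_2$ are inequivalent irreducible representations of the symmetry group $\mathbb Z/3\times\mathbb Z/3$. So on the complement the squared $L^2$ norm is $c_1|z_1|^2+c_2|z_2|^2$. After multiplying $z_1,z_2$ by real constants, the quadratic vector field $-\frac12\nabla L_3$ becomes
$$(-\bar z_1^2,-\bar z_2^2,0)=-\nabla\Phi,\qquad\Phi(z,\omega)=\tfrac13\operatorname{Re}(z_1^3+z_2^3).\tag{7.2}$$
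From now on, norms and gradients on $K$ refer to these coordinates.

For two pairs, we write $\Delta=\tilde y-y$, $w=\tilde u-u$, $n(t)=\|w\|_{C^1([t,t+1]\times X)}$ and $\vartheta=\|\tilde h-h\|_{C^2}$.

**Lemma 7.3.** *For each $\epsilon>0$ there is $\epsilon_0>0$ such that $\epsilon_0$-conical pairs satisfy, for $t\ge1$,*
$$|\dot y+\nabla\Phi(y)|\le\epsilon(|y|^2+e^{-t}),\tag{7.4}$$
$$|\dot\Delta+\nabla\Phi(\tilde y)-\nabla\Phi(y)|\le\epsilon\big(|y|+|\tilde y|+e^{-t/2}\big)|\Delta|+e^{-t/2}\big(\epsilon\,n(1)+C\vartheta\big),\tag{7.5}$$
*where $C$ does not depend on $\epsilon$.*

Proof. We claim that for each $\epsilon_1>0$ there is $C_0$ such that, if $\epsilon_0$ is small, each $t\geq1$ satisfies one of the two inequalities
$$n(t)\le C_0e^{-t/2}(n(1)+\vartheta),\qquad\|w-\Delta(t)\|_{C^1([t,t+1]\times X)}\le\epsilon_1|\Delta(t)|.$$
Suppose that both fail at times $t_j$, for pairs with $\epsilon_0\to0$ and with $C_0\to\infty$. Let $s_j\ge1$ maximize $e^{-|s-t_j|/2}n(s)$. Then
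$$n(s)\le e^{|s-s_j|/2}n(s_j)\ \text{ for all }s,\qquad e^{-s_j/2}(n(1)+\vartheta)=o(n(s_j)).$$
By Lemma 4.4, a subsequence of $w(s_j+\cdot)/n(s_j)$ converges to a nonzero $w_\infty$ such that $e^{-t}w_\infty$ is a Jacobi field on $\mathbf C$.

If $s_j$ were bounded, $w_\infty$ would vanish on a time interval, which (2.3) excludes. So $w_\infty$ is defined for all $t\in\mathbb R$ and is bounded by $e^{|t|/2}$. The spectrum of $D$ consists of integers, so (2.3) shows that $w_\infty$ is a constant element of $K$. The choice of $s_j$ now forces $s_j-t_j\to0$, and $\Delta(t_j)/n(s_j)\to w_\infty$. Thus the second inequality holds for large $j$. This proves the claim.

In both alternatives,
$$\|\tilde\xi-\xi-(\Delta,0)\|\le C\epsilon_1|\Delta|+CC_0e^{-t/2}(n(1)+\vartheta).$$
Apply this first with $(\mathbf C,h_0)$ as one of the pairs. After decreasing $\epsilon_0$, we get $\|\xi-(y,0)\|\le C\epsilon_1(|y|+e^{-t/2})$ and $C_0(\|\xi\|+\epsilon_0)\le\epsilon_1$, and the same for $\tilde\xi$.

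Let $G_2$ be the symmetric bilinear map associated with the quadratic part of $G_{h_0}$. By (7.1),
$$\dot\Delta=G_2(\tilde\xi+\xi,\tilde\xi-\xi)+O\Big(\big(\|\xi\|^2+\|\tilde\xi\|^2+\epsilon_0e^{-t}\big)\|\tilde\xi-\xi\|+e^{-t}\vartheta\Big).$$
Replace $\tilde\xi+\xi$ by $(\tilde y+y,0)$ and $\tilde\xi-\xi$ by $(\Delta,0)$, using the estimates above. For $\epsilon_1$ small this gives (7.5). In the same way, $\dot y=G_2(\xi,\xi)+O(\|\xi\|^3+\epsilon_0e^{-t})$ gives (7.4). $\square$

### 7.2 Behavior of one solution

**Lemma 7.6.** *If $\epsilon_0$ is small, then for an $\epsilon_0$-conical pair there is no time $t$ at which both $\Phi(y)\le-|y|^3/100$ and $|y|\ge e^{-t/4}$.*

Proof. Put $c=1/100$. When both inequalities hold, we have $\dot y=-\nabla\Phi+O(\epsilon|y|^2)$, and
$$|\nabla\Phi|^2=|z_1|^4+|z_2|^4\ge2^{-1/3}(3c)^{4/3}|y|^4>18c^2|y|^4.$$
Since $y\cdot\nabla\Phi=3\Phi$, at a time when $\Phi=-c|y|^3$ we get
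$$\frac d{dt}\big(\Phi+c|y|^3\big)=-|\nabla\Phi|^2+9c^2|y|^4+O(\epsilon|y|^4)<0.$$
Also $|\dot y|\le|y|/8$, because $y$ is small. So both inequalities persist for all later times. Then $\dot\Phi\le-c'|\Phi|^{4/3}$ with $\Phi<0$, and $y$ is unbounded. This is impossible. $\square$

**Lemma 7.7.** *Suppose that $\mathbf C$ is the tangent cone of $E$ at $0$. Then either $y=O(e^{-t/4})$, or $ty(t)$ converges to a point $y_*=(z_1^*,z_2^*,0)\ne0$, where each $z_i^*$ is zero or a cube root of unity.*

Proof. We first remove the rotations. For $R\in SO(4)$ near the identity, let $y_R(t)$ be the function attached to the rotated pair. It is $C^1$ in $(R,t)$. As $(R,t)\to(\mathrm{id},\infty)$, its derivative in $R$ tends to the inclusion of the rotation fields in $K$. By the implicit function theorem there is a $C^1$ path $R(t)\to\mathrm{id}$ with $y_{R(t)}(t)=(z(t),0)$.

The estimate (7.4) applies to rotated dilates of $E$, with $\epsilon$ arbitrarily small. Differentiate the relation that defines $R(t)$, and look first at the $\omega$ component. We get
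$$|\dot R|+|\dot z+\nabla\Phi(z)|=o(|z|^2+e^{-t/2}).$$
If $|z|\le e^{-t/4}$ for all large $t$, then $y=O(e^{-t/4})$.

Otherwise $|z|>e^{-t/4}$ for all large $t$, because $|\dot z|=o(|z|)$ wherever this inequality holds. Then $-\dot\Phi$ is comparable to $|z|^4$, so $\Phi$ decreases to $0$. Since $\Phi\le C|z|^3$,
$$|\dot z|\le C|z|^2\le-C\frac d{dt}\Phi^{1/3}.$$
Integrating gives $|z|\le C\Phi^{1/3}$. So $-\dot\Phi$ is comparable to $\Phi^{4/3}$, and $|z|$ is comparable to $1/t$. It follows that $R-\mathrm{id}=o(1/t)$, and $y=(z,0)+o(1/t)$.

In the time $\log t$, the bounded function $Z=tz$ satisfies $Z'=-\nabla V(Z)+o(1)$, where $V=\Phi-|Z|^2/2$. The critical points of $V$ are the finitely many solutions of $Z_i=\bar Z_i^2$. At late times $V(Z)$ cannot cross a given regular value upwards, so it converges. The limit set of $Z$ is connected and invariant under the gradient flow, and $V$ is constant on it. So it is a single critical point, and this point is not zero. $\square$

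### 7.3 End of the proof

Suppose that the cone of Section 5 is $Y\times Y$. We show that, for a suitable unit vector $k\in K$, the pairs given by Proposition 5.1 violate Lemma 7.6. We choose $\epsilon$ small, then $r$ small, and finally let $\delta\to0$.

Let $y,\tilde y$ correspond to $E_r$ and $\tilde E_\delta$. By Proposition 5.1 we may assume that (7.4) and (7.5) hold, and that
$$|\Delta(1)-\delta k|\le\epsilon\delta,\qquad n(1)\le C\delta,\qquad\vartheta\le\epsilon\delta.$$
Passing from $E$ to $E_r$ shifts time by $T=\log(1/r)$. We follow the two cases of Lemma 7.7.

*Case 1. Exponential decay.* For small $r$ we have $|y|\le\epsilon e^{-t/4}$. Take $k=(-1,0,0)$. By (7.5),
$$|\dot\Delta|\le C|\Delta|^2+C\epsilon e^{-t/4}(|\Delta|+\delta).$$
So $\Delta=\delta(k+O(\epsilon))$ up to the time $t=\delta^{-1/2}$. At that time $|y|$ and $e^{-t/4}$ are $o(\delta)$, and so $\tilde y=\delta(k+O(\epsilon))$. Since $\Phi(k)=-1/3$, this contradicts Lemma 7.6.

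*Case 2. Decay like $1/t$.* For small $r$ we have $|(t+T)y-y_*|\le\epsilon$. The symmetric matrix $A=-\nabla^2\Phi(y_*)$ has its eigenvalues in $\{2,0,-2\}$. Its eigenspace $K^+$ for the eigenvalue 2 is spanned by the directions $iz_j^*$ with $z_j^*\ne0$. Take $k\in K^+$, and write $\Delta=\Delta^++\Delta^-$ with $\Delta^+\in K^+$ and $\Delta^-\perp K^+$.

Fix a small absolute constant $\varkappa$, and take $\epsilon\ll\varkappa$. As long as $(t+T)|\Delta|\le\varkappa$, (7.5) gives
$$\Big|\dot\Delta-\frac{A\Delta}{t+T}\Big|\le\frac{C\varkappa|\Delta|}{t+T}+C\epsilon e^{-t/2}(|\Delta|+\delta).$$
By Gronwall's lemma, $|\Delta|\le C\delta t^3$ on this interval. While $|\Delta^+|\ge|\Delta^-|$, we therefore have
$$\frac d{dt}\big(|\Delta^+|-|\Delta^-|\big)\ge\frac{2|\Delta^+|-2C\varkappa|\Delta|}{t+T}-C\epsilon\delta t^3e^{-t/2}\ge-C\epsilon\delta t^3e^{-t/2}.$$
Hence $|\Delta^+|-|\Delta^-|\ge\delta/2$ on the whole interval. So the interval ends at a finite time $t_\delta$, and $t_\delta\to\infty$ as $\delta\to0$.

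Put $\lambda=t_\delta+T$, and $\hat y(s)=\lambda\tilde y(t_\delta+\lambda s)$. By (7.4), $|\hat y'+\nabla\Phi(\hat y)|\le\epsilon|\hat y|^2+o(1)$ for $s\ge0$. The point $\hat y(0)$ lies within $\epsilon$ of the compact set
$$\Sigma=\{y_*+v:\ |v|=\varkappa,\ |v^+|\ge|v^-|\},$$
which does not depend on $\epsilon$.

At each point of $\Sigma$ we have $\operatorname{Im}z_j^3\ne0$ for some $j$. Along the exact flow of (7.2), $\omega$ is constant and $(z_j^3)'=-3|z_j|^4$. So $\operatorname{Im}z_j^3$ is conserved, and every trajectory from $\Sigma$ blows up in finite time. Along it $\operatorname{Re}z_j^3\le-|z_j|^3+C$ for $j=1,2$. Hence, before blowing up, it enters the open set
$$\{\Phi<-|y|^3/100,\ |y|>1\}.$$

By the compactness of $\Sigma$, the function $\hat y$ also enters this set, if $\epsilon$ and then $\delta$ are small. At that time $|\tilde y|>1/\lambda\ge e^{-t/4}$. This again contradicts Lemma 7.6, and completes the proofs of Lemma 6.2 and Theorem 6.1. $\square$
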